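\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, geometry}
\usepackage[colorlinks=true]{hyperref}

\title[Irrationality of smooth Fano hypersurfaces]{Every smooth Fano hypersurface of small index has large degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\N{{\mathbb N}}
\def\O{{\mathcal O}}
\def\Rc{{\mathcal R}}
\def\Vc{{\mathcal V}}
\def\Pc{{\mathcal P}}
\def\Ic{{\mathcal I}}
\def\Lc{{\mathcal L}}
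\def\dra{\dashrightarrow}
\def\eps{\varepsilon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\section*{Introduction}

Let $X\subset\P^{n+1}$ be a smooth complex hypersurface of degree $d$. Much is known about the irrationality of $X$ when $X$ is very general. Koll\'ar \cite{Kol95} showed that it is not ruled once $d$ is at least about $2n/3$. After work of Totaro \cite{Tot16}, Schreieder \cite{Sch19}, Hotchkiss \cite{Hot26}, and B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ26}, it is known to be stably irrational for all $d\ge4$. These proofs use degenerations, and they do not reach an arbitrary smooth $X$. The classical tool for that purpose is the Noether--Fano method. It proves that every smooth hypersurface with $d=n+1\ge4$ is irrational \cite{IM71,dF13,Kol19}, and Pukhlikov \cite{Puk16} extended it to general hypersurfaces of large dimension with $d=n$.

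A finer question is to estimate the \textit{degree of irrationality} $\irr(X)$, the least degree of a dominant rational map $X\dra\P^n$. Projection from a point of $X$ gives $\irr(X)\le d-1$ for $d\ge2$. Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery \cite{BDELU17} proved that every smooth $X$ has $\irr(X)\ge d-n$, which says nothing in the Fano range $d\le n+1$. The first unbounded estimate in that range is due to Chen and Stapleton \cite{CS20}. By reduction modulo $p$, they showed that a very general hypersurface of fixed index and large dimension has $\irr(X)\ge\sqrt n/4$, and they raised the possibility of a linear bound. Fiammengo \cite{Fia26} has sharpened their estimate, again for very general $X$ and again with order of growth $\sqrt n$.

We prove a linear bound which holds for \emph{every} smooth hypersurface, and which allows the Fano index to grow linearly with the dimension.

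\begin{Lthm}\label{Irr}
There are absolute constants $c>0$ and $n_0$ such that every smooth complex hypersurface $X\subset\P^{n+1}$ of dimension $n\ge n_0$ and degree $d\ge(1-c)n$ satisfies
\[
\irr(X)> cd.
\]
More generally, every dominant, generically finite rational map from $X$ to a ruled variety has degree greater than $cd$.
\end{Lthm}

\noindent So throughout this range $\irr(X)$ has the same order of magnitude as $d$. As far as we know, no lower bound tending to infinity was available even for Zariski general Fano or Calabi--Yau hypersurfaces. The Noether--Fano method controls birational maps, and through covering involutions it sees maps of degree two. Maps of higher degree need not be Galois, and have been out of its reach (see the introduction of \cite{CM25}).

Theorem~\ref{Irr} comes from a positivity statement for fibrations. Although a Fano hypersurface is covered by rational curves, the fibers of a rational map to a large base must have very positive canonical class. Write $H$ for the pullback of the hyperplane class.

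\begin{Lthm}\label{Fib}
Let $X$ be as in Theorem~\ref{Irr}, and let $\varphi\colon X\dra B$ be a dominant rational map with $n/2\le\dim B<n$. If $S$ is a resolution of a component of a very general fiber, then
\[
K_S-2cd\,H
\]
is pseudoeffective. In particular, $S$ is of general type.
\end{Lthm}

Chen, Church, Ji, and Stapleton \cite{CCJS} showed that a fibration in curves on a very general hypersurface of small index has genus at least of order $\sqrt n$. They asked for obstructions to fibrations of low gonality on Fano hypersurfaces. Theorem~\ref{Fib} provides one.

\begin{Lcor}\label{Curves}
Let $X$ be as in Theorem~\ref{Irr}. If $X$ is birational to a fibration in curves, then the general fiber has gonality greater than $cd$ and genus greater than $(cd)^2$.
\end{Lcor}

\noindent Projection from a line shows that both orders of growth are optimal.

The proof takes place in characteristic zero. Its starting point is the principle, going back to Sommese \cite{Som76} and Serrano \cite{Ser87}, that a fibration on a sufficiently positive divisor should extend to the ambient variety. For a rational map the base locus stands in the way, and we do not try to extend $\varphi$. Instead we resolve $\varphi$ on a model $W\to X$ and extend sections of an adjoint divisor on $W$ to an infinitesimal neighborhood of $X$ in $\P^{n+1}$. Each normal derivative is allowed one more pole along $K_{W/X}$. The minimal model program and a Morse-type inequality, in the style of Demailly and Siu \cite{Dem85,Siu93}, show that the obstructions are exponentially fewer than the sections. Since $B$ is large, the extended sections separate many jets. If Theorem~\ref{Fib} failed, they would also have small degree on a curve in a fiber. We rule this out by computing the degree of a bundle of jets along the curve, a form of the slope method of Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16}.

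In \S1 we construct the infinitesimal neighborhoods. The extension result is proved in \S2 and the estimate for jets in \S3. They are combined in \S4. We work over $\C$. Following \cite{CS20}, we call $e=n+2-d$ the \textit{codegree}, so that $K_X=-eH$. For $\Q$-divisors, $D\le D'$ means that $D'-D$ is effective, and $D\lesssim D'$ means that it is $\Q$-linearly equivalent to an effective $\Q$-divisor.

\section{Infinitesimal neighborhoods of birational models}

In this section we transport the infinitesimal neighborhoods of a smooth hypersurface $X=\{F=0\}\subset\P^{n+1}$, with $n\ge3$, to its birational models. A \textit{model} is a smooth variety $Y$, not necessarily complete, with a birational morphism $\mu\colon Y\to X$. We write
\[
R=K_{Y/X}\sim K_Y+eH.
\]
This is an effective divisor whose components are the divisors contracted by $\mu$. As $\Pic X=\mathbb Z H$, each divisor class on $Y$ has the form $kH+G$ with $G$ supported on $R$, and we always write divisors in this form.

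Let $\Rc_k$ be the space of homogeneous rational functions of degree $k$ in $x_0,\dots,x_{n+1}$ with denominator prime to $F$. For $J\ge1$ put $\Rc_{k,J}=\Rc_k/F^J\Rc_{k-dJ}$. If $\sigma\in\Rc_{k,J}$ and $\partial$ is a product of $j<J$ operators $\partial/\partial x_i$, then $(\partial\sigma)|_X$ is a well-defined rational section of $\O_X(k-j)$.

\begin{definition}\label{Def}
Let $D=kH+G$ be a divisor on a model $Y$. The sheaf $\O_{Y,J}(D)$ assigns to a nonempty open set $U\subset Y$ the space of those $\sigma\in\Rc_{k,J}$ such that, for every $\partial$ as above of order $0\le j<J$, the restriction $(\partial\sigma)|_X$ is a regular section of $D+j(R-H)$ on $U$.
\end{definition}

Thus $\O_{Y,1}(D)=\O_Y(D)$, and forms of degree $k$ are global sections of $\O_{Y,J}(kH)$. Sections can be multiplied, by the Leibniz rule. The operator $\partial/\partial x_i$ maps $\O_{Y,J}(D)$ to $\O_{Y,J-1}(D+R-H)$. Finally, being a section is a condition on orders of vanishing along the prime divisors of $Y$. This will let us pass from one model to another.

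\begin{lem}\label{Local}
The ringed space $Y_J=(Y,\O_{Y,J})$ is a scheme, locally isomorphic to $Y\times\Spec\C[\tau]/(\tau^J)$, and $\mu$ extends to a morphism $Y_J\to\P^{n+1}$. Each $\O_{Y,J}(D)$ is a line bundle on $Y_J$, and for $j\ge1$ there are exact sequences
\[
0\longrightarrow\O_Y\big(D+j(R-dH)\big)\xrightarrow{\ F^j\ }\O_{Y,j+1}(D)\longrightarrow\O_{Y,j}(D)\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Definition~\ref{Def} is invariant under linear changes of coordinates. Since $X$ is smooth, near a given point of $Y$ we may dehomogenize with respect to $x_0$ and use affine coordinates $y_1,\dots,y_n,z$ in which $\partial F/\partial z$ is invertible. Taylor expansion
\begin{equation}\label{Taylor}
\sigma\longmapsto\sum_{j<J}\frac{1}{j!}\,\frac{\partial^j\sigma}{\partial z^j}\Big|_X\,t^j
\end{equation}
identifies $\Rc_{0,J}$ with the ring $\C(X)[t]/(t^J)$. It takes $F$ to $t$ times a unit of $\O_Y[t]/(t^J)$. Let $\delta_1,\dots,\delta_n$ be the derivations of $\C(X)$ dual to $dy_1,\dots,dy_n$. Then $\partial/\partial z$ becomes $\partial_t$, and $\partial/\partial y_i$ becomes $\delta_i-(\delta_iz)\partial_t$, where $\delta_iz$ is regular.

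Let $\rho$ and $g$ be local equations of $R$ and $G$, and put $\tau=t/\rho$. We claim that locally
\begin{equation}\label{Chart}
\O_{Y,J}(D)=g^{-1}\O_Y[\tau]/(\tau^J).
\end{equation}
The inclusion $\subset$ follows by taking powers of $\partial/\partial z$ in Definition~\ref{Def}. For the converse, contract $\rho\delta_i$ with the volume form $\rho^{-1}dy_1\wedge\dots\wedge dy_n$ on $Y$. The result is the pullback of a regular $(n-1)$-form on $X$. It restricts to zero on each component of $R$, because the image of such a component has dimension at most $n-2$. So $\rho\delta_i$ is a regular vector field tangent to all components of $R$. Therefore $\rho\,\delta_ig/g$ and $\rho\,\delta_i\rho/\rho$ are regular, and both $\delta_i$ and $\partial_t=\rho^{-1}\partial_\tau$ map
\[
g^{-1}\rho^{-j}\O_Y[\tau]\quad\text{into}\quad g^{-1}\rho^{-j-1}\O_Y[\tau].
\]
The same then holds for $\partial/\partial y_i$ and $\partial/\partial z$, and by Euler's formula for $\partial/\partial x_0$. This proves \eqref{Chart}. The morphism to $\P^{n+1}$ is given by the linear forms, which generate $\O_{Y,J}(H)$. The other assertions can be read off from \eqref{Chart}.
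\end{proof}

Now let $W$ be a projective model. Choose general coordinates and a general point $p\in W$, and translate the $y_i$ so that they vanish at $p$. By \eqref{Taylor}, global sections of $\O_{W,J}(D)$ expand as series in $\C[[y_1,\dots,y_n]][t]/(t^J)$.

We record these series by their leading terms, as in the theory of Okounkov bodies \cite{LM09}. A \textit{monomial order} is a well-ordering $\prec$ of $\N^n\times\N$ compatible with addition. The \textit{exponent} of a nonzero series is the least $(\alpha,j)$ such that $y^\alpha t^j$ occurs in it. The exponents of a space $V$ of sections are those of its nonzero elements, and there are $\dim V$ of them. For any set $\Sigma$ of monomials, Gaussian elimination gives
\begin{equation}\label{Rank}
\rk\big(V\to\C^\Sigma\big)\ \ge\ \#\{\text{exponents of $V$ in }\Sigma\},
\end{equation}
where the map extracts coefficients. Equality holds if $\Sigma$ is an initial segment of the monomials with $j<J$.

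The next lemma is a version of differentiation at a general point, as in \cite{EKL95}.

\begin{lem}\label{Down}
Fix a monomial order and a subspace $V\subset H^0(W,\O_{W,J}(D))$, and let $p$ be general. If $(\alpha,j)$ is an exponent of $V$ and $0\le\alpha'_i\le\alpha_i$ for all $i$, then $(\alpha',j)$ is an exponent of $V$.
\end{lem}

\begin{proof}
Let $\xi_{\alpha,j}\in V^*\otimes\C(X)$ send $\sum\sigma_jt^j$ to $\delta^\alpha\sigma_j$. At a general point, $(\alpha,j)$ fails to be an exponent exactly when $\xi_{\alpha,j}$ is a $\C(X)$-linear combination of the $\xi_{\beta,j'}$ with $(\beta,j')\prec(\alpha,j)$. Applying $\delta_i$ to such a relation gives one of the same kind with $\alpha_i$ increased by one.
\end{proof}

We will use Lemma~\ref{Down} for countably many spaces and orders, none depending on $p$. From now on $p$ is very general, so that it applies to all of them.

\section{Sections of adjoint divisors extend}

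Here we show that most sections of a suitable adjoint divisor extend to a neighborhood of high order. Fix the constants
\[
\kappa=10^{10},\qquad \Lambda=(16\kappa)^4,\qquad \eta=\frac1{20\Lambda},\qquad \eps=\frac{\eta}{10^6\kappa}.
\]
We assume that $n$ is sufficiently large in terms of these and that $|e|\le\eps n$. Put
\[
s=\lfloor10\eps n\rfloor,\qquad k_0=\lceil n/2\rceil .
\]
Then $s\ge8\eps n$, $e+s/2\ge2$, and $2s/d<\eta$. Let $\varphi\colon X\dra B$ be dominant, with $B$ projective and $\dim B\ge k_0$. Take a projective model $W$ on which $\varphi$ is a morphism, and let $M$ be the pullback of a very ample divisor on $B$. Then $M^{k_0}\cdot H^{n-k_0}>0$. We will freely replace $W$ by a higher model.

For rational numbers $b\ge0$ and $u\ge s/2$, consider the big divisor
\[
\Theta=R+bM+uH\sim_\Q K_W+bM+(u+e)H.
\]
Using general members of large multiples of $M$ and $H$, write $\Theta\sim_\Q K_W+\Delta$ with $\Delta$ big and $(W,\Delta)$ terminal. For a projective $\Q$-factorial klt pair with big boundary, the minimal model program with scaling exists and terminates \cite[Cor.~1.4.2]{BCHM10}. The components of $\Delta$ move, so none is contracted. The outcome is thus a $\Q$-factorial terminal variety $Y$ on which the transform of $\Theta$ is nef.

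We may assume that $\nu\colon W\to Y$ is a morphism, and we write $D^+=\nu^*\nu_*D$. The divisor $\Theta^+$ is nef and $\Theta^+\le\Theta$. By the negativity lemma \cite[Lem.~3.39]{KM98}, every nef divisor $N$ satisfies $N\le N^+$. Hence
\begin{equation}\label{Max}
N\text{ nef and }N\lesssim\Theta\quad\Longrightarrow\quad N\lesssim\Theta^+ .
\end{equation}
Moreover $0\le\Theta-\Theta^+\le R-R^+\le R$. When several adjoint divisors $\Theta$ are in play, each $\Theta^+$ refers to its own minimal model. We will often use that intersection numbers of nef divisors are monotone under $\lesssim$.

\begin{lem}\label{MinModel}
In this situation:
\begin{enumerate}
\item $H^+-H\le\frac2s R$;
\item there is an open set $U\subset Y$, with complement of codimension at least $3$, which is a model of $X$;
\item $H^i(U,L)=H^i(Y,L)$ for $i=0,1$ and every Weil divisor $L$ on $Y$.
\end{enumerate}
\end{lem}

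\begin{proof}
From $\Theta^+\le\Theta$ and $M\le M^+$ we get $R-R^+\ge u(H^+-H)$. Since $R^+\ge0$, this gives (1). It also gives
\[
K_{W/Y}=(R-R^+)+e(H^+-H)\ge(u+e)(H^+-H)\ge2(H^+-H).
\]
Being terminal, $Y$ is smooth in codimension $2$. Suppose that $Y\dra X$ is undefined along a subvariety of codimension $2$. Blowing it up produces a divisor, which we may assume lies on $W$, with coefficient $1$ in $K_{W/Y}$ and coefficient at least $1$ in $H^+-H$. This contradicts the last inequality. So for (2) we take the set of smooth points at which $Y\dra X$ is defined. A $\Q$-Cartier Weil divisor on a klt variety defines a Cohen--Macaulay sheaf \cite[Cor.~5.25]{KM98}. The local cohomology of $\O_Y(L)$ along $Y\setminus U$ therefore vanishes in degrees at most $2$, and (3) follows.
\end{proof}

The degree of $\varphi$ can be arbitrarily large. We compensate by choosing the coefficient $b$ carefully.

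\begin{lem}\label{Scale}
There is a rational number $b>0$ such that the divisor $Q=(R+bM+sH)^+$ and the numbers $a_i=Q^i\cdot H^{n-i}$ satisfy
\[
\frac{a_i}{a_{i-1}}\ge\Lambda s\quad(1\le i\le k_0),\qquad\qquad \frac{a_i}{a_{i-1}}\le2\Lambda s\quad(k_0\le i\le n).
\]
\end{lem}

\begin{proof}
Write $Q_b=(R+bM+sH)^+$, and let $r(b)$ be the corresponding ratio $a_{k_0}/a_{k_0-1}$. The sequence $a_i$ is log concave \cite[Ex.~1.6.4]{Laz04}, so it suffices to arrange $\Lambda s\le r(b)\le2\Lambda s$. Let $kH$ be the class of the pushforward of $M$ to $X$. By \eqref{Max} and the negativity lemma over $X$,
\[
bM+sH\lesssim Q_b\lesssim(bk+s)H.
\]
Thus $r(b)\to s$ as $b\to0$, while
\[
r(b)\ge\frac{b^{k_0}\,M^{k_0}\cdot H^{n-k_0}}{d\,(bk+s)^{k_0-1}}\longrightarrow\infty\qquad\text{as }b\to\infty .
\]
For $b'\le b$, \eqref{Max} gives $(b'/b)Q_b\lesssim Q_{b'}\lesssim Q_b$, so $r(b)\le(b/b')^nr(b')$. Start with a small $b$ and multiply it repeatedly by $1+\frac1{2n}$. The first time that $r(b)\ge\Lambda s$, we also have $r(b)\le2\Lambda s$.
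\end{proof}

Fix this $b$ and $Q$, and note that $sH\lesssim Q$. Sections will be extended one order at a time, each step taking place on its own minimal model.

\begin{construction}\label{Chain}
For rational $\lambda\in[0,\eta]$ put
\[
\Theta_\lambda=(1+\lambda)R+bM+\max\{2s-\lambda d,\,s\}\,H .
\]
Then $\Theta_\lambda/(1+\lambda)\sim_\Q K_W+\Delta_\lambda$ is of the type considered above, and we use the same general divisors for all $\lambda$. As $\lambda$ increases, $\Delta_\lambda$ decreases along the line segment from $\Delta_0$ to $\Delta_{s/d}$, and then along the segment from $\Delta_{s/d}$ to $\Delta_\eta$.

Start from a minimal model for $\Delta_0$. Run the $(K+\Delta_{s/d})$-program with scaling of $\Delta_0-\Delta_{s/d}$, followed by the $(K+\Delta_\eta)$-program with scaling of $\Delta_{s/d}-\Delta_\eta$. This gives a finite sequence of varieties containing a minimal model $Y_\lambda$ for each $\Theta_\lambda$. (The inequality $\Theta_\lambda^+\le\Theta_\lambda$ persists along the way. Each step is trivial for the divisor at which it is performed, and lowering the coefficients of the nef divisors $M$ and $H$ only increases $\Theta-\Theta^+$.) For $\lambda\le\lambda'$, every prime divisor of $Y_{\lambda'}$ is also a prime divisor of $Y_\lambda$.

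We now fix $W$ so that it dominates all the $Y_\lambda$ and the minimal model defining $Q$.
\end{construction}

For a large and sufficiently divisible integer $m$, set
\[
A=Q+\tfrac s2H,\qquad D=m(R+bM+2sH),\qquad J=\eta m .
\]

\begin{prop}\label{Extend}
There are an integer $0\le j_0\le ms/2d$ and a subspace $V\subset H^0(W,mA)$ with
\[
\dim V\ge\frac13\cdot\frac{m^nA^n}{n!}
\]
which have the following property. For every $v\in V$ there is a global section $\sigma$ of $\O_{W,J}(D+2mR)$ with
\[
\sigma\equiv F^{j_0}\,x_0^{ms/2-j_0d}\,v\pmod{F^{j_0+1}}.
\]
\end{prop}

\begin{proof}
For $0\le j<J$ let $U_j\subset Y_{j/m}$ be the model given by Lemma~\ref{MinModel}, and put $L_j=D+j(R-dH)$. Divisors on $W$ and their transforms are denoted by the same letters.

\medskip\noindent\textit{Step 1: extending order by order.} We define subspaces $\Vc_j\subset H^0(U_j,\O_{U_j,j+1}(D))$, beginning with $\Vc_0=H^0(U_0,D)$. Each prime divisor of $U_j$ is a prime divisor of $U_{j-1}$, so $\Vc_{j-1}\subset H^0(U_j,\O_{U_j,j}(D))$. Let $\Vc_j$ be its preimage. By Lemma~\ref{Local},
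\[
\dim\Vc_j\ge\dim\Vc_{j-1}+h^0(U_j,L_j)-h^1(U_j,L_j).
\]
Filter $\Vc=\Vc_{J-1}$ by divisibility by powers of $F$. The graded pieces are subspaces $V_j\subset H^0(U_j,L_j)$, and
\begin{equation}\label{Codim}
\sum_{j<J}\codim V_j\le\sum_{j<J}h^1(U_j,L_j).
\end{equation}

\medskip\noindent\textit{Step 2: returning to $W$.} Let $\sigma\in\Vc$, let $\partial$ have order $j<J$, and put $\lambda=j/m$. The reduction of $\sigma$ modulo $F^{j+1}$ lies in $\Vc_j$. So $(\partial\sigma)|_X$ is a section on $U_j$, and hence on $Y_\lambda$, of
\[
D+j(R-H)=m\Theta_\lambda+u'H,\qquad u'=\min\{j(d-1),\,ms-j\}\in[0,ms].
\]
By Lemma~\ref{MinModel}(1), the pullback of this divisor from $Y_\lambda$ to $W$ is at most $D+j(R-H)+2mR$. Therefore $\Vc\subset H^0(W,\O_{W,J}(D+2mR))$.

\medskip\noindent\textit{Step 3: bounding the obstructions.} We use a uniform form of asymptotic Riemann--Roch. Let $Z$ be a smooth projective variety of dimension $r$. If $D'$ is an integral divisor whose class differs by a bounded amount from a nef class $N$ of size $O(m)$, then
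\[
h^0(Z,D')=N^r/r!+O(m^{r-1}),\qquad h^1(Z,D')=O(m^{r-1}).
\]
Indeed, adding a suitable fixed very ample divisor to $D'$ kills its higher cohomology, by Kodaira vanishing, and changes each $h^i$ by $O(m^{r-1})$.

With $\lambda=j/m$ we have $L_j=m\Theta_\lambda-u_jH$, where $u_j=\max\{jd-ms,0\}\le md$. Put $D_j=\lfloor m\Theta_\lambda^+\rfloor$. As $H\le H^+$, we have $\lfloor L_j^+\rfloor\le D_j-u_jH$, and so
\[
\nu_*\O_W(D_j-u_jH)=\O_{Y_\lambda}(L_j).
\]
Lemma~\ref{MinModel}(3) and the Leray spectral sequence give $h^1(U_j,L_j)\le h^1(W,D_j-u_jH)$. Restricting $u_j$ times to a fixed smooth $Z\in|H|$, we obtain
\[
h^1(W,D_j-u_jH)\le h^1(W,D_j)+u_j\,h^0(Z,D_j|_Z).
\]
If $u_j>0$, then $\Theta_\lambda\lesssim(1+\eta)(R+bM+sH)$, and $\Theta_\lambda^+\lesssim(1+\eta)Q$ by \eqref{Max}. Hence, uniformly in $j$,
\[
h^1(U_j,L_j)\le nd\,(1+\eta)^na_{n-1}\frac{m^n}{n!}+O(m^{n-1}).
\]
Since $J=\eta m$ and $\eta<1$, it follows from \eqref{Codim} that some $j_0\le ms/2d$ satisfies
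\begin{equation}\label{Obs}
\codim V_{j_0}\le\frac{2nd^2}{s}(1+\eta)^na_{n-1}\frac{m^n}{n!}.
\end{equation}

\medskip\noindent\textit{Step 4: counting the sections.} Lemma~\ref{Scale} gives $a_{n-i}\ge a_{n-1}(2\Lambda s)^{-i}$ for $1\le i\le n-k_0$. So
\[
A^n\ge\sum_{i=1}^{n-k_0}\binom ni a_{n-i}\Big(\frac s2\Big)^i\ge\left(\Big(1+\frac1{4\Lambda}\Big)^{n-k_0}-1\right)a_{n-1}.
\]
We have $(1+\eta)^2<1+\frac1{4\Lambda}$, $n-k_0\ge(n-1)/2$, and $d\le2n$. For $n$ large, the right side of \eqref{Obs} is therefore at most $\frac12m^nA^n/n!$. Multiplication by $x_0^{ms/2-j_0d}$ embeds $H^0(W,mA)$ in $H^0(U_{j_0},L_{j_0})$. Let $V$ be the preimage of $V_{j_0}$. Since $A$ is nef, $V$ has the stated dimension for large $m$, and Step 2 supplies the sections $\sigma$.
\end{proof}

\section{Sections of small degree separate few jets}

We now prove an estimate in the opposite direction: if a divisor has small degree on a curve through $p$, then its sections on a neighborhood cannot have exponents with many large entries. The model is the bundle of $N$-jets of $\O(\ell)$ on $\P^{n+1}$, which has slope $\ell-N$ and so cannot be generated by sections when $N>\ell$. In this section $W$ is any projective model and $D$ is any divisor on it.

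Put $w=\lfloor n/10^4\rfloor$. Call a monomial order \textit{admissible} if $t\prec y^\alpha$ whenever $|\alpha|>w$.

\begin{prop}\label{Jets}
Assume $n\ge10^6$ and $|e|\le n/10^4$, and fix an admissible order. Let $\gamma\colon T\to W$ be a nonconstant map from a smooth projective curve whose image contains $p$, and put $h=H\cdot\gamma$. Let $q$ be a multiple of $100$, sufficiently large in terms of $n$, and suppose that
\[
R\cdot\gamma\le\frac{nh}{10^4},\qquad D\cdot\gamma\le\frac{nqh}{10^3}.
\]
Then no section of $\O_{W,21q}(D)$ has an exponent $(\alpha,0)$ with $\alpha_i\ge q$ for at least $n/8$ indices $i$.
\end{prop}

\begin{proof}
Suppose that such an exponent exists, and let $I=\{i:\alpha_i\ge q\}$. Put
\[
J=21q,\qquad\ell=nq,\qquad N=1.01\,\ell,\qquad\Lc=\O_{W,J}(D+\ell H),
\]
and
\[
\Sigma=\{(\beta,j)\in\N^n\times\N:\ |\beta|+j\le N,\ j<J\}.
\]
We will show that the sections of $\Lc$ generate almost all $N$-jets at $p$, while the bundle of these jets along $\gamma$ is too negative for that.

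\medskip\noindent\textit{Step 1: two counts.} Choose a lattice point of the simplex $|\beta|+j\le N$ at random. As $q\to\infty$, the point $(\beta,j)/N$ becomes uniformly distributed in the standard simplex of dimension $n+1$. There a given coordinate exceeds $x$ with probability $(1-x)^{n+1}$, and two given coordinates do so with probability at most $(1-x)^{2n+2}$.

Take $x=q/N=1/(1.01n)$. The number of $i\in I$ with $\beta_i\ge q$ then has mean at least $|I|/3\ge n/24$, and its variance is at most its mean. By Chebyshev's inequality it is less than $n/50$ with probability at most $96/n$.

Next take $x=J/N$, so that $(n+1)x>20$. Then $\Sigma$ contains more than half of the lattice points, and
\[
\int_0^xu\,(n+1)(1-u)^n\,du=\frac{1-(1-x)^{n+1}\big(1+(n+1)x\big)}{n+2}>\frac{1-10^{-6}}{n+2}.
\]
We conclude that for large $q$:
\begin{enumerate}
\item[(a)] all but a fraction $200/n$ of the points of $\Sigma$ have $\beta_i\ge q$ for at least $n/50$ indices $i\in I$;
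\item[(b)] the average of $j$ over $\Sigma$ is at least $(1-10^{-6})N/(n+2)$.
\end{enumerate}

\medskip\noindent\textit{Step 2: the points in \textup{(a)} are exponents of $H^0(\Lc)$.} Let $\zeta$ be $z$ minus the Taylor polynomial of degree $w$ of the function $z|_X$ in the variables $y$ at $p$. It is a polynomial of degree at most $w$, and it expands as $t$ plus terms of degree greater than $w$ in $y$. By admissibility its leading monomial is $t$.

Let $(\beta,j)$ be as in (a). Put $\beta_i'=q$ if $i\in I$ and $\beta_i\ge q$, and $\beta'_i=0$ otherwise. By Lemma~\ref{Down}, some section $\sigma$ of $\O_{W,J}(D)$ has exponent $(\beta',0)$. The polynomial $y^{\beta-\beta'}\zeta^j$ has degree at most
\[
N-\frac{nq}{50}+21qw\le(1.01-0.02+0.0021)\,\ell<\ell .
\]
Its product with $\sigma$ is a section of $\Lc$ with exponent $(\beta,j)$. Lemma~\ref{Down} also shows that $(0,0)$ is an exponent. So $D$ has a section not vanishing at $p$, and $D\cdot\gamma\ge0$.

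\medskip\noindent\textit{Step 3: the bundle of jets.} Let $\Ic$ be the ideal of the graph of $\gamma$ in $T\times W_J$, and put
\[
\Pc=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\Lc\otimes\O/\Ic^{N+1}\big).
\]
By Lemma~\ref{Local}, this is a vector bundle on $T$ whose fiber at a point over $p$ is $\C^\Sigma$. Filter it by powers of the ideal of $W\subset W_J$, and then by powers of $\Ic$. The graded pieces are
\[
\gamma^*\Big(\O_W\big(D+\ell H+j(R-dH)\big)\otimes\Sym^i\Omega_W\Big),\qquad i+j\le N,\quad j<J.
\]
Taking averages over $\Sigma$, we get
\[
\frac{\deg\Pc}{\rk\Pc}=(D+\ell H)\cdot\gamma+\avg(|\beta|)\,\frac{K_W\cdot\gamma}{n}-\avg(j)\,(dh-R\cdot\gamma).
\]
Here $K_W\cdot\gamma=R\cdot\gamma-eh\le2\cdot10^{-4}nh$ and $dh-R\cdot\gamma\ge(1-2\cdot10^{-4})(n+2)h$. So (b) yields
\begin{equation}\label{Slope}
\frac{\deg\Pc}{\rk\Pc}\le1.001\,\ell h-0.9995\,Nh<-\frac{\ell h}{200}.
\end{equation}

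\medskip\noindent\textit{Step 4: the contradiction.} The bundle $\Omega=\Ic/\Ic^2$ has rank $n+1$. The morphism $W_J\to\P^{n+1}$ gives a map $\gamma^*\Omega_{\P^{n+1}}\to\Omega$, which is an isomorphism over $p$. Since $\Omega_{\P^{n+1}}(2)$ is globally generated, $\Omega(2H)$ is generically generated by its sections. The $\Ic$-adic graded pieces of $\Pc$ are quotients of $\gamma^*\O_W(D+\ell H)\otimes\Sym^i\Omega$ with $i\le N$. It follows that every quotient bundle of $\Pc$ has slope at least $-2Nh$.

Let $\Pc'\subset\Pc$ be the saturation of the image of $H^0(\Lc)\otimes\O_T$. Then $\deg\Pc'\ge0$. By Step 2 and \eqref{Rank}, the rank of $\Pc/\Pc'$ is at most $(200/n)\rk\Pc$. Therefore
\[
\frac{\deg\Pc}{\rk\Pc}\ge-2Nh\cdot\frac{200}n=-\frac{404\,\ell h}{n},
\]
which contradicts \eqref{Slope}.
\end{proof}

\section{Irrationality of smooth hypersurfaces}

It remains to show that the sections produced in \S2 have the exponents forbidden in \S3. We return to the assumptions and notation of \S2, with $W$ as fixed in Construction~\ref{Chain}. The coordinates are general with respect to $W$, and $p\in W$ is very general.

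\begin{thm}\label{Disc}
Let $\gamma\colon T\to W$ be a nonconstant map from a smooth projective curve which passes through $p$ and is contracted by $\varphi$. Then
\[
K_{W/X}\cdot\gamma>\frac s4\,H\cdot\gamma .
\]
\end{thm}

\begin{proof}
Put $h=H\cdot\gamma$ and suppose that $R\cdot\gamma\le sh/4$. Let $m$ be large and divisible, and take $j_0$ and $V$ from Proposition~\ref{Extend}. Set
\[
k_1=\lfloor n/4\rfloor,\qquad k_2=\lceil n/8\rceil,\qquad q_1=\frac{\kappa ms}{n},\qquad q=10^{-6}q_1=\frac{10^4ms}{n}.
\]
Note that $q_1\le10\eps\kappa m=10^{-5}J$.

\medskip\noindent\textit{Step 1: some exponent of $V$ has at least $k_1$ entries $\ge q_1$.} Here exponents lie in $\N^n$, and we use the lexicographic order. Suppose the claim fails. Then each exponent has all its entries less than $q_1$ outside some set $I$ of $k_1$ indices. By Lemma~\ref{Down}, replacing those entries by zero gives another exponent.

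Let $W_I\subset W$ be the preimage of the general linear section $\{y_i=0,\ i\notin I\}$ through $p$. It is smooth and irreducible of dimension $k_1$. By \eqref{Rank}, at most $h^0(W_I,mA)$ exponents are supported in $I$. As $A\lesssim2Q$, we find
\[
\dim V\le\binom n{k_1}\,\frac{(2m)^{k_1}a_{k_1}}{k_1!}\;q_1^{\,n-k_1}+O(m^{n-1}).
\]
If this happens for arbitrarily large $m$, then $\frac13A^n\le(4\kappa)^na_{k_1}s^{n-k_1}$. On the other hand, Lemma~\ref{Scale} and $k_0-k_1\ge n/4$ give
\[
A^n\ge a_{k_0}\Big(\frac s2\Big)^{n-k_0}\ge2^{-n}\Lambda^{n/4}a_{k_1}s^{n-k_1}=(8\kappa)^na_{k_1}s^{n-k_1},
\]
a contradiction. So by Lemma~\ref{Down} there is a set $I$ of $k_1$ indices such that every $\alpha$ supported in $I$ with entries less than $q_1$ is the exponent of some $v_\alpha\in V$. Let $\sigma_\alpha$ be the section attached to $v_\alpha$ by Proposition~\ref{Extend}.

\medskip\noindent\textit{Step 2: passing to an admissible order.} We have no control over the terms of $\sigma_\alpha$ of higher order in $t$, so a second count is needed. Order the pairs $(\alpha,j)$ first by $\sum_{i\notin I}\alpha_i$, then by $|\alpha|+wj$, and then lexicographically. This order $\prec$ is admissible, and
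\[
\Sigma'=\{(\alpha,j):\ \alpha\text{ is supported in }I,\ \ |\alpha|+wj\le nq_1,\ \ j<J\}
\]
is an initial segment of the monomials with $j<J$.

The space $\Vc'=H^0\big(W,\O_{W,J}(D+2mR+msH)\big)$ contains the sections $x_0^{ms-id}F^i\sigma_\alpha$ for $0\le i\le ms/d$. In the order which compares powers of $t$ first and is then lexicographic, their exponents are the distinct pairs $(\alpha,j_0+i)$. These lie in $\Sigma'$, since $j_0+i\le2ms/d<J$ and $|\alpha|+w(j_0+i)\le nq_1/4+2ms$. Applying \eqref{Rank} to both orders, we see that $\Vc'$ has at least
\[
\frac{ms}{d}\,q_1^{k_1}
\]
exponents in $\Sigma'$ for the order $\prec$.

Now $\binom{nq_1+k_2}{k_2}\le(25q_1)^{k_2}$ and $k_1-k_2\ge k_1/3$. So the number of points of $\Sigma'$ for which at most $k_2$ entries of $\alpha$ are $\ge q$ is at most
\[
J\cdot2^{k_1}\binom{nq_1+k_2}{k_2}q^{k_1-k_2}\le m\,50^{k_1}10^{-6(k_1-k_2)}q_1^{k_1}\le m\,2^{-k_1}q_1^{k_1}.
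\]
As $2^{-k_1}<s/d$, some $\sigma\in\Vc'$ has a $\prec$-exponent $(\alpha,j)\in\Sigma'$ with $\alpha_i\ge q$ for at least $n/8$ indices $i$.

\medskip\noindent\textit{Step 3: differentiating in the normal direction.} Since $(\alpha,j)\in\Sigma'$, we have
\[
j\le nq_1/w\le2\cdot10^4q_1\le J/5,
\]
and so $J-j\ge21q$. Differentiate $\sigma$ exactly $j$ times with respect to $z$, multiply by $x_0^j$, and reduce modulo $F^{21q}$. Because $\partial/\partial z=\partial_t$, the result has exponent $(\alpha,0)$. It is a section of $\O_{W,21q}(D')$, where
\[
D'=D+2mR+msH+jR=(3m+j)R+mbM+3msH .
\]
As $M\cdot\gamma=0$ and $R\cdot\gamma\le sh/4\le nh/10^4$, we have
\[
D'\cdot\gamma\le4msh\le\frac{nqh}{10^3}.
\]
This contradicts Proposition~\ref{Jets}.
\end{proof}

Every largeness condition on $n$ used above depends only on the fixed constants. Let $n_0$ satisfy all of them together with $\eps n_0\ge4$, and put $c=\eps/6$.

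\begin{proof}[Proof of Theorem~\ref{Fib}]
The conclusion does not depend on the resolution. So we may take $S$ to be a component of a very general fiber of $W\to B$, for a projective model $W$ of our choice. Then $K_S=(R-eH)|_S$. The hypothesis $d\ge(1-c)n$ gives $e\le\eps n$.

If $e<-\eps n$, then $d\le2n-e\le3|e|/\eps$. Hence $-e\ge2cd$, and the claim follows because $R|_S$ is effective.

If $|e|\le\eps n$, choose $W$ as in Theorem~\ref{Disc}. Every curve $\gamma$ through a very general point of $S$ satisfies
\[
K_S\cdot\gamma\ge\Big(\frac s4-e\Big)H\cdot\gamma\ge\eps n\,H\cdot\gamma\ge2cd\,H\cdot\gamma .
\]
A divisor on a smooth projective variety is pseudoeffective if it has nonnegative degree on all covering families of curves \cite[Thm.~0.2]{BDPP13}. Thus $K_S-2cdH$ is pseudoeffective. Since $H|_S$ is big, so is $K_S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Curves}]
Let $T$ be the normalization of a component of a general fiber. Write $g$ for its genus, $\delta$ for its gonality, and $h$ for its degree in $\P^{n+1}$. Theorem~\ref{Fib} gives
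\[
2g-2\ge2cd\,h .
\]
The function field of $T$ is generated by a function of degree $\delta$ together with a general linear combination of the affine coordinates, which has degree at most $h$. Riemann's inequality \cite[Cor.~3.11.4]{Sti09} then gives $g\le(\delta-1)(h-1)$. Therefore $\delta>cd$. Since $h\ge\delta$, we also get $g>cdh>(cd)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Irr}]
Let $f\colon X\dra Z\times\P^1$ be dominant and generically finite. Each component of a general fiber of $X\dra Z$ is a curve mapping to $\P^1$ with degree at most $\deg f$. By Corollary~\ref{Curves}, $\deg f>cd$. This applies in particular to maps to $\P^n$.
\end{proof}

\begin{remark}
Smoothness of $X$ is essential. A hypersurface with a point of multiplicity $d-2$ has degree of irrationality at most $2$, and for $d=n+1$ such a hypersurface can be terminal. The step that fails is Lemma~\ref{Local}. Likewise, Theorem~\ref{Fib} needs a base whose dimension is linear in $n$, since the fibers of a general linear projection to $\P^j$ have canonical class $(j-e)H$.
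\end{remark}

\begin{remark}
The constant $c$ is explicit but extremely small, and we have not tried to optimize it. The argument determines the order of growth of $\irr(X)$, not its value. It would be interesting to know whether a very general hypersurface in the range of Theorem~\ref{Irr} has $\irr(X)=d-1$, as is the case for $d\ge2n+1$ \cite{BDELU17}.
\end{remark}

\end{document}
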